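\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\RP{\mathbb{RP}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\wh{\widehat}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title{Proper harmonic embeddings in Whitney's dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every open Riemannian manifold of dimension $n\ge2$ embeds properly into $\R^{2n}$ by harmonic functions. This lowers the bound $2n+1$ obtained by Greene and Wu in 1975, and it is sharp when $n$ is a power of two. More precisely, in codimension at least three every proper smooth embedding into a Euclidean space is isotopic to a proper harmonic one, whatever the metric. We also construct a proper harmonic embedding of the unit disc into $\R^3$, disproving a conjecture of Alarc\'on and L\'opez.
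\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

How many harmonic functions does it take to embed a Riemannian manifold? We compare this number with the number of smooth functions needed for the same purpose. Throughout the paper, $M$ is an \emph{open} Riemannian manifold of dimension $n\ge 2$: it is smooth, connected, noncompact and without boundary. The metric is smooth and need not be complete.

\begin{definition}
A map $M\to\R^N$ is \emph{harmonic} if its components are annihilated by the Laplace--Beltrami operator $\Delta$. The \emph{harmonic embedding dimension} $h(M)$ is the least $N$ for which there is a proper harmonic embedding $M\to\R^N$. We write $s(M)$ for the least $N$ for which there is a proper smooth embedding.
\end{definition}

Clearly $s(M)\le h(M)$. The inequality can be strict: the unit disc $\D$ has $s(\D)=2$, while $h(\D)\ge3$ by the theorem of Heinz \cite{Heinz} that no diffeomorphism $\D\to\R^2$ is harmonic.

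Greene and Wu \cite{GW} proved that $h(M)\le 2n+1$. General position cannot give more, since transverse double points in $\R^{2n}$ survive small perturbations. The only general improvement known to us is due to Alarc\'on and L\'opez \cite{AL}. Answering a question from \cite{AFL}, they showed that $h(M)\le4$ for every \emph{orientable surface}, by a construction which starts from a holomorphic function. Their introduction records three problems.
\begin{enumerate}[\rm (A)]
\item Is $2n+1$ the smallest possible bound in the theorem of Greene and Wu?
\item Does $h(M)\le4$ hold for nonorientable surfaces \cite[Remark 1.4]{AL}?
\item They conjecture that there is no proper harmonic embedding $\D\to\R^3$ \cite[Remark 1.3]{AL}.
\end{enumerate}
We settle all three. Precise statements are given in the respective sections.

The main result, Theorem \ref{th:main}, says that every proper embedding $M\to\R^N$ with $N\ge n+3$ is isotopic to a harmonic one. Hence $h(M)=s(M)$ whenever $s(M)\ge n+3$, so in this range the problem is purely topological. The theorem is proved in Section \ref{sec:proof}, after preparations in Sections \ref{sec:approx} and \ref{sec:cover}. In Section \ref{sec:surfaces} we answer (B) affirmatively. Together with \cite{AL}, these results give $h(M)\le 2n$ for all $n\ge2$ (Corollary \ref{cor:2n}), so the answer to (A) is negative in every dimension. Finally, in Section \ref{sec:disc} we show that the conjecture in (C) is false.

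The idea common to the three proofs is taken from the work of Alarc\'on and Forstneri\v c on Oka-1 manifolds \cite[Lemma 4.1]{AF}. To approximate a holomorphic map while keeping its values in a tube of lines, they apply Runge's theorem to one component after another. Each new component is uncontrolled on some set, and that set is placed where the other components already force the desired conclusion. We use this principle to keep a map injective and proper. Correcting one component at a time is also the basis of the removal of singularities of Gromov and Eliashberg \cite{GE} (see also \cite[Sect.\ 2.1]{Gromov}), which Sz\H ucs \cite{Szucs} applied to smooth embeddings. Other borrowed ideas are credited where they are used.

\section{A proper embedding of codimension at least three is isotopic to a harmonic one}\label{sec:main}

\begin{theorem}\label{th:main}
Let $M$ be an open Riemannian manifold of dimension $n\ge2$, and let $N\ge n+3$. Every proper smooth embedding $M\to\R^N$ is isotopic, through proper embeddings, to a proper harmonic embedding.
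\end{theorem}

\begin{corollary}
We have $s(M)\le h(M)\le\max\{s(M),n+3\}$. In particular, $\R^n$ with an arbitrary metric embeds properly and harmonically into $\R^{n+3}$.
\end{corollary}

To deduce a bound depending only on $n$, we need Whitney's theorem \cite{Whitney} for proper embeddings. It is usually stated without properness, so we include the argument. We claim no novelty for it; we recall the use of a tree for this purpose from a MathOverflow answer by S.\ Melikhov.

\begin{proposition}\label{prop:Whitney}
If $n\ge3$ then $s(M)\le 2n$.
\end{proposition}

\begin{proof}
Take a smooth exhaustion function $\rho>0$ on $M$ for which all integers are regular values. Form a locally finite tree $T$ whose vertices of level $k\ge-1$ are the components of $\{\rho>k\}$, each joined to the vertex of the preceding level which contains it. Let $C_k(x)$ be the component of $\{\rho>k\}$ containing $x$. If $\rho(x)=k+t$ with $0<t\le1$, send $x$ to the point with parameter $t$ on the edge from $C_{k-1}(x)$ to $C_k(x)$. This is a proper continuous map $M\to T$, which we compose with a proper embedding $T\to\R^{2n}$.

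For each $k$, the sets $C\cap\{\rho\ge k+1\}$, with $C$ a component of $\{\rho>k\}$, have pairwise disjoint closed images. A sufficiently fine approximation by a self-transverse immersion $g$ is proper and keeps these images disjoint. It follows that the pairs $x_i\ne y_i$ with $g(x_i)=g(y_i)$ can be joined by a locally finite family of arcs in $M$.

Near each $x_i$ create one more double point $g(x_i')=g(y_i')$ by Whitney's local modification. Join $x_i$ to $x_i'$ and $y_i$ to $y_i'$ by a locally finite family of disjoint arcs avoiding the other double points. Choose the sign of the new point (for odd $n$, the order of $x_i',y_i'$) so that the two intersections have opposite signs when local orientations are transported along the arcs. The resulting Whitney circles form a locally finite family. Since $\R^{2n}$ is simply connected at infinity, they bound a locally finite family of discs. As $n\ge3$, generic such discs are embedded, pairwise disjoint, and meet $g(M)$ only along their boundaries. Whitney moves in small disjoint neighbourhoods of the discs give a proper embedding.
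\end{proof}

\begin{corollary}\label{cor:2n}
Every open Riemannian manifold of dimension $n\ge2$ admits a proper harmonic embedding into $\R^{2n}$. If $n$ is a power of two, then $2n$ cannot be lowered.
\end{corollary}

\begin{proof}
For $n\ge3$ we have $2n\ge n+3$, so Proposition \ref{prop:Whitney} and Theorem \ref{th:main} apply. For $n=2$ use \cite[Theorem 1.1]{AL} in the orientable case and Theorem \ref{th:nonor} otherwise.

A proper embedding of $\RP^n$ minus a point into $\R^{2n-1}$ extends to a topological embedding $\RP^n\to S^{2n-1}$, which omits a point. By Thom \cite{Thom}, a closed $n$-manifold which embeds topologically in $\R^{n+k}$ has dual Stiefel--Whitney classes $\bar w_i=0$ for $i\ge k$. However, $\bar w_{n-1}(\RP^n)\ne0$ when $n$ is a power of two.
\end{proof}

Theorem \ref{th:main} is proved as follows. If we delete one component of a generic embedding, the others fail to be an injective immersion only on a set $\Sigma\subset M$ of codimension at least two. Such a set does not separate $M$, so the deleted component can be approximated along $\Sigma$ by a global harmonic function (Section \ref{sec:approx}). Its values off $\Sigma$ matter only for properness. To take care of that, we also control each component on a union of disjoint balls, these unions being chosen to cover $M$ (Section \ref{sec:cover}).

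\section{Harmonic approximation on thin sets and archipelagos}\label{sec:approx}

A compact set $L\subset M$ is \emph{Runge} if $M\setminus L$ has no relatively compact component. Such a set has a basis of compact Runge neighbourhoods. We use the theorem of Lax and Malgrange \cite{Lax,Malgrange} (see also \cite{BB}): \emph{a function harmonic near a Runge set $L$ is a uniform limit on $L$ of functions harmonic on $M$.} The two lemmas below are variants of known theorems of Mergelyan and Carleman type; compare \cite{Gardiner}.

\begin{lemma}\label{lem:Mergelyan}
Let $L\subset M$ be a Runge set and $g$ a smooth function on $M$ with $\Delta g=0$ almost everywhere on $L$. There are a smooth function $\varphi$ of arbitrarily small $C^1$ norm and a harmonic function $u$ on $M$ such that $u=g+\varphi$ near $L$.
\end{lemma}

\begin{proof}
Fix a smoothly bounded domain $\Omega\Subset M$ containing $L$ and a number $p>n$. By the $W^{2,p}$ estimate and the Sobolev embedding, the solution of $\Delta w=F$ on $\Omega$ with zero boundary values satisfies
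\begin{equation}\label{eq:Lp}
 \|w\|_{C^1(\overline\Omega)}\le C_\Omega\|F\|_{L^p(\Omega)}.
\end{equation}
Let $\chi_0$ and $\psi$ be cut-off functions supported in $\Omega$ and equal to $1$ near $L$, and take $F=\psi\Delta g$. Keeping $\chi_0$ fixed and shrinking the support of $\psi$ to $L$ makes $\|F\|_{L^p}$ as small as we wish. The function $g_1=g-\chi_0w$ is harmonic near a compact Runge neighbourhood $L'$ of $L$. Approximate it on $L'$ by a harmonic function $u$ on $M$. By interior estimates, the approximation holds in $C^1$ on compact subsets of $\mathring L'$. Set $\varphi=-\chi_0w+\chi_1(u-g_1)$, where $\chi_1$ is a cut-off function supported in $\mathring L'$, equal to $1$ near $L$, and chosen before $u$.
\end{proof}

Given a continuous function $\epsilon:M\to(0,\infty)$, we say that $\tilde g$ is \emph{$\epsilon$-close} to $g$ if $|\tilde g-g|+|d\tilde g-dg|<\epsilon$ at every point. Consider the $2n$-dimensional manifold
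\[
 Y=\{(x,y)\in M\times M:x\ne y\}\ \sqcup\ \{\xi\in TM:\xi\ne0\}.
\]
A map $g:M\to\R^k$ of class $C^1$ induces $\delta g:Y\to\R^k$ by
\[
 \delta g(x,y)=g(x)-g(y),\qquad \delta g(\xi)=dg(\xi).
\]
Thus $g$ is an injective immersion if and only if $\delta g$ has no zeros. A smooth function $g$ is \emph{transverse on} a submanifold $Z\subset Y$ if $0$ is a regular value of $\delta g|_Z$.

Fix a harmonic embedding $H:M\to\R^{2n+1}$, furnished by \cite{GW}. Since $\delta H$ has no zeros, the map $(\omega,a)\mapsto\delta g(\omega)+a\cdot\delta H(\omega)$ is a submersion on $Z\times\R^{2n+1}$. By Sard's theorem,
\begin{equation}\label{eq:Sard}
 g+a\cdot H\ \text{ is transverse on $Z$ for almost every $a\in\R^{2n+1}$.}
\end{equation}

\begin{definition}
An \emph{archipelago} in $M$ is the union of a locally finite, possibly empty, family of pairwise disjoint sets homeomorphic to the closed $n$-ball. These sets are its \emph{islands}.
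\end{definition}

A connected open subset of $M$ remains connected when we remove an island contained in it (by Alexander duality), or a closed set of zero Hausdorff measure $\Hcal^{n-1}$.

\begin{lemma}\label{lem:Carleman}
Let $E\subset M$ be an archipelago, $g$ a smooth function on $M$ which is harmonic near $E$, $Z_1,\dots,Z_m$ submanifolds of $Y$, and $\epsilon>0$ a continuous function.
\begin{enumerate}[\rm (a)]
\item There is a smooth function which is $\epsilon$-close to $g$, harmonic near $E$, and transverse on every $Z_i$.
\item Let $\Sigma\subset M$ be closed with $\Hcal^{n-1}(\Sigma)=0$. There are a harmonic function $u$ on $M$, transverse on every $Z_i$, and a $C^1$ function $\tilde g$, $\epsilon$-close to $g$, such that $u=\tilde g$ and $du=d\tilde g$ at all points of $E\cup\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an exhaustion $\varnothing=K_0\subset K_1\subset\cdots$ of $M$ by Runge sets, with $K_k\subset\mathring K_{k+1}$, such that each island lies in $\mathring K_k$ or is disjoint from $K_k$. To obtain such a set from any compact set, add the islands meeting it, pass to a small compact neighbourhood, and fill in the relatively compact complementary components. Let $\chi_k$ be a cut-off function supported in $K_{k+1}$ which equals $1$ near $K_k$ and vanishes near the islands outside $K_k$. Exhaust each $Z_i$ by compact sets $Z_{i,k}$ involving only points of $\mathring K_k$. Transversality at the points of $Z_{i,k}$ is stable under perturbations which are $C^2$-small on a suitable compact subset of $\mathring K_k$.

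For (a) take $g+\sum_k\chi_k\,a_k\cdot H$. The vectors $a_k$ are chosen successively, by \eqref{eq:Sard}, so that the $k$th partial sum is transverse at the points of all $Z_{i,k}$. If they decrease fast enough, the sum has the stated properties.

For (b) we construct smooth functions $g_k$, harmonic near $K_k\cup E$, starting with $g_0=g$. Assume that $g_{k-1}$ is given. By the remark preceding the lemma,
\[
 L=K_{k-1}\cup\big((E\cup\Sigma)\cap K_{k+1}\big)
\]
is a Runge set. Since $\Sigma$ has zero volume, $\Delta g_{k-1}=0$ almost everywhere on $L$. Lemma \ref{lem:Mergelyan} gives a harmonic function $u_k$ on $M$ with $u_k=g_{k-1}+\varphi_k$ near $L$, where $\chi_k\varphi_k$ is as small as desired in $C^1$. Adding a small term $a\cdot H$ to both $u_k$ and $\varphi_k$, we make $u_k$ transverse on every $Z_i$. Set
\[
 g_k=g_{k-1}+\chi_k(u_k-g_{k-1}).
\]
This function equals $u_k$ near $K_k$ and is harmonic near $K_k\cup E$. Moreover,
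\begin{equation}\label{eq:increment}
 g_k-g_{k-1}=\chi_k\varphi_k\quad\text{near } K_{k-1}\cup E\cup\Sigma.
\end{equation}
Let the $C^1$ norms of $\chi_k\varphi_k$ decrease fast enough. Then $\tilde g=g+\sum_k\chi_k\varphi_k$ is $\epsilon$-close to $g$. By \eqref{eq:increment} and interior estimates, $g_k$ converges locally with all derivatives to a harmonic function $u$, which is transverse at the points of every $Z_{i,k}$. Summing \eqref{eq:increment} shows that $u$ and $\tilde g$ agree to first order on $E\cup\Sigma$.
\end{proof}

\section{Covering a manifold by archipelagos}\label{sec:cover}

Lemma \ref{lem:Carleman} requires a function which is already harmonic near the islands. We now arrange this for $n+2$ archipelagos covering $M$. Sharing the task of properness among several harmonic functions goes back to Greene and Wu \cite{GW}. Here it must be done by a perturbation which is small in $C^1$ on all of $M$.

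\begin{lemma}\label{lem:small}
Given a smooth function $g$ and a continuous function $\epsilon>0$ on $M$, there is a continuous function $\mu>0$ with the following property. If $A\subset M$ is closed and $\int_A\mu\,dV<1$, then some smooth function $\epsilon$-close to $g$ is harmonic near $A$.
\end{lemma}

\begin{proof}
Fix an exhaustion $\Omega_1\Subset\Omega_2\Subset\cdots$ of $M$ by smoothly bounded domains, and cut-off functions $0\le\chi_k\le1$ supported in $\Omega_{k+1}$ and equal to $1$ on $\Omega_k$. For $k\le0$ put $\Omega_k=\varnothing$ and $\chi_k=0$. The function $\mu$ will be specified below. Take an open set $W\supset A$ with $\int_W\mu\,dV<1$, and a smooth function $0\le\psi\le1$ supported in $W$ and equal to $1$ on an open set $V\supset A$. Define $g_0=g$ and $g_k=g_{k-1}-\chi_kw_k$, where
\[
 \Delta w_k=\psi(1-\chi_{k-2})\Delta g_{k-1}\ \text{ on }\Omega_{k+1},
 \qquad w_k=0\ \text{ on } b\Omega_{k+1}.
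\]
On $V\cap\Omega_k$ we have $\Delta g_k=\chi_{k-2}\Delta g_{k-1}$, so by induction $g_k$ is harmonic there. Furthermore,
\[
 \Delta g_k=\big(1-\chi_k\psi(1-\chi_{k-2})\big)\Delta g_{k-1}
 -2\langle d\chi_k,dw_k\rangle-w_k\Delta\chi_k.
\]
Hence there are numbers $0<\eta_k<2^{-k}$, depending only on $\epsilon$ and the cut-off functions $\chi_k$, such that $\|w_k\|_{C^1}\le\eta_k$ implies that $|\Delta g_k|\le|\Delta g_{k-1}|+1$ and that $g_k$ is $2^{-k}\epsilon$-close to $g_{k-1}$. If these bounds hold for all indices below $k$, then $|\Delta g_{k-1}|\le|\Delta g|+k$, and \eqref{eq:Lp} gives
\[
 \|w_k\|_{C^1}\le C_k\operatorname{vol}\big(W\cap(\Omega_{k+1}\setminus\Omega_{k-2})\big)^{1/p},
\]
with $C_k$ independent of $W$ and $\psi$. The shells $\Omega_{k+1}\setminus\Omega_{k-2}$ form a locally finite family, so we can choose $\mu\ge(C_k/\eta_k)^p$ on the $k$th shell for every $k$. Then $\|w_k\|_{C^1}\le\eta_k$ for all $k$. The limit of $g_k$ is $\epsilon$-close to $g$ and harmonic on $V$. It is smooth because $\chi_kw_k$ is harmonic on $\Omega_{k-2}$.
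\end{proof}

\begin{lemma}\label{lem:cover}
Given smooth functions $f_1,\dots,f_{n+2}$ and a continuous function $\epsilon>0$ on $M$, there are archipelagos $E_1,\dots,E_{n+2}$ covering $M$ and smooth functions $\tilde f_j$, $\epsilon$-close to $f_j$, such that $\tilde f_j$ is harmonic near $E_j$.
\end{lemma}

\begin{proof}
Let $\mu$ satisfy Lemma \ref{lem:small} for each of $f_2,\dots,f_{n+2}$, and let $\Omega_k$ be as in its proof.

We begin with $f_1$. Fix a shell $S=\Omega_k\setminus\overline\Omega_{k-1}$ and a small number $\eta>0$. By Vitali's theorem, $S$ contains finitely many disjoint closed geodesic balls $B(x,r)$, with radii as small as we wish, which cover $S$ up to volume $\eta$. As $H$ is an immersion, there is a harmonic function $u_x=c_x+a_x\cdot H$ agreeing with $f_1$ to first order at $x$, with $a_x$ bounded for $x\in S$. On $B(x,r)$ we have $|u_x-f_1|\le Cr^2$ and $|du_x-df_1|\le Cr$. Replace $f_1$ there by $f_1+\chi(u_x-f_1)$, where the cut-off function $\chi$ is supported in the interior of $B(x,r)$, equals $1$ near $B(x,(1-\eta)r)$, and satisfies $|d\chi|\le C/(\eta r)$. The change is $O(r/\eta)$ in $C^1$.

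Do this in every shell, choosing first $\eta$ and then the radii small enough. Let $E_1$ be the union of all the balls $B(x,(1-\eta)r)$. The resulting function $\tilde f_1$ is $\epsilon$-close to $f_1$ and harmonic near $E_1$, and the closed set $A=M\setminus\mathring E_1$ satisfies $\int_A\mu\,dV<1$.

Lemma \ref{lem:small} now gives $\tilde f_2,\dots,\tilde f_{n+2}$, harmonic on an open set $V\supset A$. Triangulate $M$ and consider the closed stars, in the second barycentric subdivision, of the barycentres of the simplices. They are closed $n$-balls covering $M$, and those belonging to simplices of the same dimension are pairwise disjoint. If the triangulation is fine enough, every star meeting $A$ lies in $V$. For $k=0,\dots,n$, let $E_{k+2}$ be the union of the stars which belong to $k$-simplices and meet $A$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Let $f=(f_1,\dots,f_N):M\to\R^N$ be a proper embedding. Embeddings form an open set in the fine $C^1$ topology \cite[Ch.\ 2, Theorem 1.4]{Hirsch}. Thus, for a suitable continuous $\epsilon>0$, every $C^1$ map whose components are $\epsilon$-close to those of $f$ is an embedding. We keep the letter $f$ for the map obtained after each step.

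\smallskip
\noindent{\em Step 1: All components tend to $+\infty$.}
After a translation, $0\notin f(M)$. Since $n<N-1$, the map $f/|f|$ omits a point of $S^{N-1}$. After a rotation this point is $-e$, where $e=(1,\dots,1)/\sqrt N$. Let $\Phi_t$ be the gradient flow of $\omega\mapsto\omega\cdot e$ on the sphere. The directions of the points of $f(M)$ in any closed ball centred at $0$ form a compact set omitting $-e$. Hence there is a smooth function $\tau\ge0$ on $[0,\infty)$, vanishing near $0$, such that the diffeomorphism $r\omega\mapsto r\Phi_{\tau(r)}(\omega)$ of $\R^N$ carries $f(M)$ into a narrow cone around $e$. This diffeomorphism is isotopic to the identity. We may therefore assume that $f_j(x)\to+\infty$ as $x$ diverges in $M$, for every $j$.

\smallskip
\noindent{\em Step 2: Archipelagos and general position.}
By Lemma \ref{lem:cover} we may assume that $f_j$ is harmonic near an archipelago $E_j$, where $E_1\cup\dots\cup E_{n+2}=M$ and $E_j=\varnothing$ for $j>n+2$.

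For $I\subset\{1,\dots,N\}$ put $f_I=(f_i)_{i\in I}$ and $Z_I=\{\delta f_I=0\}\subset Y$, with $Z_\varnothing=Y$. Call $f$ \emph{generic} if $0$ is a regular value of every $\delta f_I$. Then $Z_I$ is a submanifold of dimension $2n-|I|$, empty if this number is negative. We make $f$ generic by applying Lemma \ref{lem:Carleman}(a) to $f_1,\dots,f_N$ in turn, making $f_j$ transverse on all $Z_I$ with $I\subset\{1,\dots,j-1\}$.

If the perturbations in this step are fine enough, the components still tend to $+\infty$, and the linear homotopies consist of proper embeddings.

\smallskip
\noindent{\em Step 3: Replacing the components.}
For $j=1,\dots,N$ in turn, we replace $f_j$ by a harmonic function differing from it by less than $1$ on $E_j$, so that the map remains a generic proper embedding. Suppose that this has been done for the indices below $j$. Let $I=\{1,\dots,N\}\setminus\{j\}$.

The map $f_I$ is proper. If $j<N$, this holds since $f_N$ has not been changed. If $j=N$, then $I$ contains $1,\dots,n+2$. For these indices $f_i$ still tends to $+\infty$ along $E_i$, and the sets $E_i$ cover $M$.

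Let $\Sigma$ be the set of points $x\in M$ such that $df_I$ is not injective at $x$, or $f_I(x)=f_I(y)$ for some $y\ne x$. It is a smooth image of the manifold $Z_I$, whose dimension is $2n-N+1\le n-2$. Hence $\Hcal^{n-1}(\Sigma)=0$. The set $\Sigma$ is also closed. Indeed, the singular set of $f_I$ is closed. If $x_k\to x$ and $f_I(x_k)=f_I(y_k)$ with $y_k\ne x_k$, then by properness a subsequence of $y_k$ converges to a point $y$ with $f_I(y)=f_I(x)$. Either $y\ne x$, or $f_I$ is not injective near $x$ and hence is singular at $x$.

Choose $\epsilon\le1$ for the current embedding $f$ as at the beginning of this section. Apply Lemma \ref{lem:Carleman}(b) to $f_j$, $E_j$, $\Sigma$ and the submanifolds $Z_J$ with $J\subset I$, obtaining $u$ and $\tilde g$. For $t\in[0,1]$ the map $(f_I,(1-t)f_j+t\tilde g)$ is an embedding, so $(1-t)\delta f_j+t\,\delta\tilde g$ has no zeros on $Z_I$. Elements of $Z_I$ involve only points of $\Sigma$, and therefore $\delta u=\delta\tilde g$ on $Z_I$. It follows that
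\[
 \big(f_I,\,(1-t)f_j+tu\big),\qquad t\in[0,1],
\]
are injective immersions. They are proper since $f_I$ is, so they form an isotopy of proper embeddings. The map at $t=1$ is generic since $u$ is transverse on every $Z_J$, and $|u-f_j|<1$ on $E_j$. This closes the induction, and after $N$ replacements all components are harmonic. \qed

\section{Nonorientable surfaces in $\R^4$}\label{sec:surfaces}

In codimension two the set $\Sigma$ may separate $M$, and the preceding proof does not apply. For surfaces we use a branched covering instead.

\begin{theorem}\label{th:nonor}
Every nonorientable open Riemannian surface $M$ admits a proper harmonic embedding into $\R^4$.
\end{theorem}

We follow the plan of \cite{AL}, where the fibres of an almost proper holomorphic function are separated by two harmonic functions. Our base is a half-plane, and the extension step is modelled on \cite[Lemma 4.1]{AF}.

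The orientation cover $R$ of $M$ is an open Riemann surface with a fixed-point-free antiholomorphic involution $\iota$. For a holomorphic function $z$ put $z^*=\overline{z\circ\iota}$.

\begin{lemma}\label{lem:z}
There is a holomorphic function $z=z^*$ on $R$ without real critical values such that all components of the sets $\{|z|\le r\}$ are compact.
\end{lemma}

\begin{proof}
This is a symmetric version of a theorem of Bishop \cite{Bishop}. We use Baire's theorem in the real Fr\'echet space of holomorphic functions with $z=z^*$. As $\iota$ has no fixed points, these functions realize every $1$-jet at any given point. The equations $\Im z=0$, $dz=0$ are three real conditions on a surface. By Sard's theorem, the functions for which they have no solution in a given compact set form a dense open set.

Exhaust $R$ by connected, invariant, smoothly bounded Runge sets $R_l$. For each $k$, the functions satisfying $|z|>k$ on $bR_l$ for some $l\ge k$ form an open set. To see that it is dense, take a large $l$. By Ahlfors \cite{Ahlfors} there is a nonconstant continuous function $a$ on $R_l$, holomorphic in the interior, with $|a|=1$ on $bR_l$. Add $C(aa^*)^\nu$ to a given $z$, with $C>k+\max_{R_l}|z|$ and $\nu$ large. Then approximate on $R_l$ by Mergelyan's theorem and symmetrize. A function lying in all these dense open sets has the stated properties.
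\end{proof}

Fix such a function $z$. The maps $q=\Re z+i|\Im z|$ and $P=(\Re z,\Re (z^2))$ descend to $M$. They have the same fibres, $P$ is harmonic, and a set on which $P$ is bounded is one on which $q$ is bounded. The differential of $P$ is invertible except at the critical points of $z$ and along the smooth curves $\{\Im z=0\}$. On these curves its kernel is the normal direction.

Write $D_r=\{\zeta\in\C:|\zeta|\le r,\ \Im\zeta\ge0\}$. Let $\Omega$ be a component of $\{|q|<s\}$. It is relatively compact, and $q$ is a proper open map from $\Omega$ onto $B=\{|\zeta|<s,\ \Im\zeta\ge0\}$. Off the real axis and a finite set of critical values it is a finite covering. For a compact set $A\subset B$ put $\wh A=\Omega\cap q^{-1}(A)$. Each component of $\Omega\setminus\wh A$ maps onto a component of $B\setminus A$. Hence $\wh A$ is Runge in $\Omega$ whenever $B\setminus A$ is connected, as it will be for all sets on which we approximate.

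A smooth map $y$ from a neighbourhood of $\wh A$ to $\R^2$ is \emph{admissible over $A$} if $(P,y)$ is injective on $\wh A$ and immersive at its points. This condition is open in $C^1$, and it then holds over a neighbourhood of $A$.

\begin{lemma}\label{lem:extend}
Let $0\le r<r'<s$. Every harmonic map $y$ admissible over $D_r$ is a uniform limit on $\wh D_r$ of harmonic maps $\Omega\to\R^2$ admissible over $D_{r'}$.
\end{lemma}

\begin{proof}
Increasing $r$ and $r'$ slightly, we assume that $r>0$ and that no critical value has modulus $r$ or $r'$. Join the critical values in $D_{r'}\setminus D_r$ to $D_r$ by disjoint smooth arcs in the interior of $D_{r'}$, each meeting $D_r$ only at an endpoint. Let $A$ be the union of these arcs, $D_r$, and the segment $[-r',r']$.

We extend $y$ from a neighbourhood of $\wh D_r$ to a smooth map admissible over $A$. Over the two new real segments it suffices to keep the values on different branches distinct and the normal derivatives nonzero. Near the points over a critical value, take for $y$ local diffeomorphisms onto pairwise disjoint discs. Over the rest of each arc we must join two ordered configurations of distinct points in $\R^2$, which is possible since the configuration space is connected. By Lemma \ref{lem:Mergelyan} we may now assume that $y$ is harmonic on $\Omega$ and admissible over a thin regular neighbourhood $A'$ of $A$ in $D_{r'}$.

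The closure $C$ of $D_{r'}\setminus A'$ is a disc, attached to $A'$ along an arc $\alpha$. The rest of its boundary lies on the circle $|\zeta|=r'$, and $q$ is a trivial covering over $C$. Over each point of $\alpha$, some linear combination of the components of $y$ separates the sheets. Divide $\alpha$ into consecutive closed subarcs $\alpha_i$ and choose linear forms $\ell_i$ such that $\ell_i\circ y$ separates the sheets over $\alpha_i$. Join the division points to the circle by disjoint arcs crossing $C$. Redefine $y$ smoothly over these arcs, keeping it unchanged near $\wh{A'}$ and nearly constant on each lifted arc. Apply Lemma \ref{lem:Mergelyan} again and thicken the arcs. We obtain
\[
 D_{r'}=A''\cup C_1\cup\dots\cup C_m,
\]
where the $C_i$ are disjoint closed discs, each attached to $A''$ along an arc, with the rest of its boundary on the circle. The map $y$ is harmonic on $\Omega$ and admissible over $A''$, and $\ell_i\circ y$ separates the sheets over $A''\cap C_i$.

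Choose linear coordinates $y=(y_1,y_2)$ with $y_2=\ell_1\circ y$. Then $y_2$ separates the sheets over a thin closed collar of $A''\cap C_1$ in $C_1$. Let $C'$ be the closure of the rest of $C_1$, a disc disjoint from $A''$. By the theorem of Lax and Malgrange, we can replace $y_1$ by a harmonic function on $\Omega$ which approximates $y_1$ near $\wh{A''}$ and approximates distinct constants on the sheets over $C'$. The new function is uncontrolled over the collar, but there the sheets are separated by $y_2$. Hence $y$ becomes admissible over $A''\cup C_1$. If the approximation is close, the conditions on the remaining discs persist, and we treat them one by one in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonor}]
There are harmonic maps admissible over $D_0=\{0\}$: near the points of $\wh D_0$ take $y=c_i+(\Im z,0)$, using local lifts to $R$ and distinct constants $c_i$. By Lemma \ref{lem:extend}, admissible harmonic maps exist over every $D_r$ with $r<s$.

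Fix $x_0\in M$. For integers $k>|q(x_0)|$, let $L_k$ be the component of $q^{-1}(D_k)$ containing $x_0$. These compact sets exhaust $M$, and $L_k\subset\mathring L_{k+1}$. We construct harmonic maps $y^k$ near $L_k$ such that $(P,y^k)$ is an injective immersion on $L_k$. The first exists by the previous paragraph.

Given $y^k$, let $\Omega$ be the component of $\{|q|<k+2\}$ containing $x_0$. The set $L_k$ is open and closed in the locally connected set $\wh D_k$. Near $\wh D_k\setminus L_k$, extend $y^k$ by an admissible harmonic map, translated so far that its modulus exceeds both $k$ and $\max_{L_k}|y^k|$. The result is admissible over $D_k$. Lemma \ref{lem:extend} approximates it by a map $y^{k+1}$ admissible over $D_{k+1}$, and
\[
 \max\{|q|,|y^{k+1}|\}>k\quad\text{on } L_{k+1}\setminus L_k.
\]
If the errors decrease fast enough, $y^k$ converges to a harmonic map $y$ on $M$. It is so close to $y^{k+1}$ on $L_{k+1}$ that $(P,y)$ is an injective immersion on $L_k$ and $\max\{|q|,|y|\}>k-1$ on $L_{k+1}\setminus L_k$, for every $k$. Thus $(P,y):M\to\R^4$ is a proper embedding.
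\end{proof}

\section{A proper harmonic embedding of the disc in $\R^3$}\label{sec:disc}

\begin{theorem}\label{th:disc}
There is a proper harmonic embedding $\D\to\R^3$. Hence $h(\D)=3$.
\end{theorem}

We replace $\D$ by the upper half-plane. For $t\in\C$ we use the oblique coordinates
\[
 b=\Re t+\Im t,\qquad r=\Im t,
\]
both of which are harmonic. The first component of the embedding will be $b$. The other two must separate the points of each ray $\{b=\text{const},\ r>0\}$. They are uncontrolled on alternating layers which accumulate at the real axis. The next lemma ensures that, on the side of a layer facing the axis, the corresponding function is essentially at least as large as anywhere farther up the same ray. It is a variant of the classical construction of entire functions which are bounded outside a half-strip.

\begin{lemma}\label{lem:ridge}
Given a continuous function $w:\R\to(0,\infty)$ and numbers $\epsilon,T>0$, there are a harmonic function $f$ on $\C$ and a continuous function $0<\tilde w\le w/2$ such that the following hold for all $b\in\R$.
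\begin{enumerate}[\rm (a)]
\item If $r\ge w(b)$, then $|f(b,r)|\le\epsilon$ and $|\partial_rf(b,r)|\le\epsilon$.
\item If $0\le r\le\tilde w(b)$ and $r'\ge r$, then $f(b,r')-f(b,r)\le\epsilon(r'-r)$.
\item If $0\le r\le\tilde w(b)$, then $f(b,r)\ge-\epsilon$. If also $|b|\le T$, then $f(b,r)\ge T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first map a strip conformally into $U=\{|r|<w(b)\}$. For a small $\eta\in(0,1/4]$, the function $m(s)=\eta\min\{1,\operatorname{dist}(s,\C\setminus U)\}$ on $\R$ is positive and $\eta$-Lipschitz. The solution of $\tau'=m(\tau)$, $\tau(0)=0$, is a $C^1$ diffeomorphism of $\R$, and $\log\tau'$ is $\eta$-Lipschitz. Define the entire function
\[
 \psi(\zeta)=\frac1{\sqrt\pi}\int_\R\tau(\xi)\,e^{-(\zeta-\xi)^2}d\xi,
 \qquad \zeta=\sigma+i\theta.
\]
It is real on $\R$. The kernel has integral $1$, and $|\tau'(\xi)/\tau'(\sigma)-1|\le e^{\eta|\xi-\sigma|}-1$. Hence, for $|\theta|\le5$ and an absolute constant $C_0$,
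\[
 |\psi(\zeta)-\tau(\sigma)|\le C_0\,\tau'(\sigma),\qquad
 |\psi'(\zeta)-\tau'(\sigma)|\le C_0\,\eta\,\tau'(\sigma).
\]
Fix $\eta$ with $C_0\eta<1/2$. Then $\psi$ maps the strip $|\theta|\le5$ into $U$, and $\Re\psi'>|\Im\psi'|$ there. In particular $\psi$ is injective on the strip. It is proper there since $\psi(\zeta)-\tau(\sigma)$ is bounded. Let $\zeta(t)=\sigma+i\theta$ be its inverse. Since $\tau'(\sigma)\ge\tau'(0)e^{-\eta|\sigma|}$, the Cauchy estimates give
\[
 |\zeta'|\le Ce^{|\sigma|/4},\qquad|\zeta''|\le Ce^{|\sigma|/2}
 \qquad\text{for }|\theta|\le3.
\]

For $\lambda\ge1$ put $G=\exp(\zeta+\lambda e^\zeta)$, regarded as a function of $t$. Let $0\le\chi\le1$ be a smooth function of $\theta$, equal to $1$ for $|\theta|\le2\pi/3$ and to $0$ for $|\theta|\ge3$. Extended by zero, $\chi G$ is smooth on $\C$ and supported in $U$. On the support of $\alpha=G\,\partial\chi/\partial\bar t$ we have $\cos\theta\le-1/2$. Therefore
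\[
 |\alpha|+|\nabla\alpha|\le C\exp\big(\sigma+|\sigma|/2-\lambda e^\sigma/4\big),
\]
with $C$ independent of $\lambda$. As $\psi'$ is bounded, $\alpha$ and $\nabla\alpha$ tend to zero in $L^1(\C)\cap L^\infty(\C)$ when $\lambda\to\infty$. Hence the Cauchy transform $v=\alpha*\frac1{\pi t}$ and its gradient tend to zero uniformly on $\C$. The function $\chi G-v$ is entire, and we set $f=\Re(\chi G-v)$.

On the real axis $G$ is positive and increasing, and it tends to $+\infty$ with $\lambda$. Choose $\lambda$ so large that $|v|\le\epsilon/2$ and $|\partial_rv|\le\epsilon/2$ on $\C$, and $G>T+\epsilon$ on $[-T,T]$. Then (a) holds, and the inequalities in (c) are strict at $r=0$.

Along the curve $\theta\mapsto\psi(\sigma+i\theta)$, the coordinate $r$ has derivative $\Re\psi'>0$ and the coordinate $b$ has derivative $\Re\psi'-\Im\psi'>0$. So if the point $t=\psi(\sigma+i\theta)$ has coordinates $(b,r)$ with $r\ge0$, then $\theta\ge0$ and $b\ge\psi(\sigma)$. Consequently
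\[
 |G(t)|\le\exp(\sigma+\lambda e^\sigma)=G(\psi(\sigma))\le G(b).
\]
This inequality is the reason for using oblique rays. It yields
\[
 f(b,r')-f(b,0)\le\epsilon r'/2\qquad\text{for all } r'\ge0.
\]
The difference quotient $(f(b,r')-f(b,r))/(r'-r)$ extends continuously to $r'=r$, and it is at most $\epsilon/2$ when $r=0\le r'$. By compactness it is less than $\epsilon$ for $r\le r'\le w(b)$ and all small $r\ge0$, locally uniformly in $b$. By (a), the inequality in (b) then holds for $r'>w(b)$ as well. Thus (b) and (c) hold for a sufficiently small positive continuous function $\tilde w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disc}]
Put $w_0=1$. For $j=1,2,\dots$, apply Lemma \ref{lem:ridge} with $w=w_{j-1}$, $\epsilon=2^{-j-1}$ and $T=j$, obtaining $f_j$ and $w_j=\tilde w$. Since $w_j\le2^{-j}$, condition (a) shows that the series
\[
 u_1=-r+\sum_{j\text{ odd}}f_j,\qquad u_2=-r+\sum_{j\text{ even}}f_j
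\]
converge locally uniformly on $\{r>0\}$ to harmonic functions. We claim that $(b,u_1,u_2)$ is a proper embedding.

Given a point $(b,r)$ with $r>0$, let $j\ge0$ be the least index with $r>w_j(b)$. Let $u$ be the one of $u_1,u_2$ whose series does not contain $f_j$ (either one if $j=0$). For a term $f_i$ of $u$ with $i<j$ we have $r\le w_i(b)$, so (b) and (c) apply. For a term with $i>j$ we have $r>w_{i-1}(b)$, so (a) applies at $r$ and at all larger values. As $\sum_i2^{-i-1}=1/2$, we get
\[
 u(b,r')-u(b,r)\le-\tfrac12(r'-r)\qquad\text{for all } r'\ge r.
\]
Hence the map is injective. It is an immersion because $\partial_ru(b,r)\le-1/2$.

Consider a divergent sequence in the half-plane along which $b$ is bounded. After passing to a subsequence, $r\to\infty$ or $r\to0$. In the first case, eventually $u_1\le-r+1/2$, which tends to $-\infty$. In the second case $j\to\infty$, since each $w_i$ is bounded away from zero on bounded intervals. The series for $u$ contains $f_{j-1}$, so eventually $u\ge-r+(j-1)-1/2$, which tends to $+\infty$. Thus the map is proper.
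\end{proof}

Our methods leave the following questions open.

\begin{problem}
\begin{enumerate}[\rm (a)]
\item Does Theorem \ref{th:main} hold for $N=n+2$?
\item Does every open Riemann surface admit a proper harmonic embedding into $\R^3$?
\end{enumerate}
\end{problem}

\end{document}
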